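\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\IET}{IET}
\DeclareMathOperator{\Card}{Card}
\DeclareMathOperator{\Score}{Score}

\title{Relative property (T) for groups of interval exchanges and linear involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the group of interval exchanges, with or without flips, whose data belong to a finitely generated subgroup $\Lambda$ of the circle. Under a Diophantine condition, which holds for almost every $\Lambda$ of rank at least three, we prove that a set of transformations built from finitely many isometries has relative property~(T) if and only if its elements have a bounded number of singularities. It follows that the group of interval exchange transformations does not have the Haagerup property and is not weakly amenable.
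\end{abstract}

\section{Introduction}

An interval exchange cuts a circle into finitely many arcs and reassembles them by rotations. Allowing reflections as well gives the interval exchanges with flips, which include the linear involutions of Danthony and Nogueira~\cite{DN}. The algebra attached to one such map is well understood. Berth\'e, Delecroix, Dolce, Perrin, Reutenauer and Rindone~\cite{BDDPRR} showed that the return words of a linear involution without connection give bases of a free group, and they used ramified coverings to obtain bases of all its subgroups of finite index.

Much less is known about the group $\IET$ formed by all interval exchanges. Katok asked whether it contains a nonabelian free group. Pairs generating such a group are rare, both topologically (Dahmani, Fujiwara and Guirardel~\cite{DFG}, under an irreducibility assumption) and in measure (Gou\"ezel~\cite{Gouezel}). Following the work of Juschenko and Monod on topological full groups~\cite{JM}, Juschenko, Matte Bon, Monod and de la Salle~\cite{JMMS} proved that a subgroup of $\IET$ is amenable when its angles of rotation generate a group of rank at most two. Their proof relies on the recurrence of $\Z^2$, and the case of higher rank is discussed in~\cite{JMMS,Garban}.

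A weaker requirement than amenability is the Haagerup property, which for a countable group means the existence of a proper affine isometric action on a Hilbert space. Both amenable groups and free groups have it. There is a natural action of $\IET$ on a Hilbert space which counts singularities, and it is known that $\IET$ contains no infinite group with Kazhdan's property~(T) \cite{DFG,Cornulier21}. This action is not proper, since it does not see where the singularities are located. We show here that, from rank three on, no action on a Hilbert space can see it.

Let $\Lambda$ be a finitely generated subgroup of the circle. We call it \emph{thick} if, for some $a<1/2$, every arc of small length $\delta$ contains an element of word length at most $\delta^{-a}$. Almost every triple generates a thick group, and so does the triple $(2^{1/4},2^{1/2},2^{3/4})$. Let $\Gamma$ be the group of interval exchanges, with or without flips, whose data lie in a thick group $\Lambda$. Our results are the following.
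\begin{itemize}
\item Let $X\subset\Gamma$ be a set of transformations built from a fixed finite set of isometries of the circle. Then $X$ has relative property~(T) in $\Gamma$ if and only if the number of singularities is bounded on $X$ (Theorem~\ref{theoremMain}). In that case, $X$ moves any given point by a bounded amount in every affine isometric action of $\Gamma$ on a Hilbert space.
\item The group $\Gamma$ does not have the Haagerup property and is not weakly amenable. The same is true of $\IET$, which contains finitely generated simple groups without the Haagerup property (Corollary~\ref{corollaryHaagerup}).
\end{itemize}
These groups are a fortiori nonamenable. Rank three is optimal by~\cite{JMMS}, because the only subsets of an amenable group with relative property~(T) are the finite ones. Our results do not decide Katok's question.

The basic infinite set with relative property~(T) comes from double coverings. It consists of the maps which exchange two copies of an interval over a variable subinterval. These maps commute, so that a unitary representation gives a spectral measure, as in the arguments of Burger~\cite{Burger} and Shalom~\cite{Shalom} for $\Z^2\rtimes\mathrm{SL}_2(\Z)$. We read this measure as a random colouring of $\Lambda$. The main step is to show that a random colouring which is almost invariant under a suitable finite set of interval exchanges has almost the same marginal at all points of $\Lambda$ (Theorem~\ref{theoremFlat}).

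For this, we show that any variation in the density of a colouring produces a \emph{test}, which recognizes whether two short arcs are adjacent. Such a test cannot survive cutting and regluing. The variation may occur arbitrarily far from the origin, and the test is brought back to a fixed scale by an induction with summable losses. In passing from a radius $R$ in $\Lambda$ to a radius $N$, we lengthen the arcs by a factor $(R/N)^C$. Averaging gains almost the square root of this factor, and the gain has to exceed $R/N$. Thus $C>2$, which explains the exponent $1/2$ in the definition of thickness. Two tools are borrowed from statistics, namely medians of means~\cite{NY} and the exponential mechanism of McSherry and Talwar~\cite{MT}.

Section~\ref{sectionPrelim} contains the definitions and the examples of thick groups. Colourings and tests are introduced in Section~\ref{sectionTests}. The inductive step is carried out in Section~\ref{sectionScale} and applied to almost invariant measures in Section~\ref{sectionMeasures}. The main results are proved in Section~\ref{sectionMain}.

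\section{Interval exchanges, thick groups and rigid sets}\label{sectionPrelim}

In this section, we define the groups to be studied, the Diophantine condition and relative property~(T).

\subsection{Interval exchanges}

Let $\T=\R/\Z$ and let $\Lambda$ be the subgroup generated by $\alpha_1,\ldots,\alpha_d\in\T$. We write $|x|$ for the word length of $x\in\Lambda$ with respect to these generators. Points of $\T$ close to $0$ are identified with real numbers.

\begin{definition}[Interval exchange groups]
The group $\IET^{\pm}(\Lambda)$ consists of the bijections of $\T$, taken modulo finite sets, which have the form $x\mapsto\pm x+\alpha$ with $\alpha\in\Lambda$ on each arc of a finite partition with endpoints in $\Lambda$. The subgroup in which only the sign $+$ occurs is denoted by $\IET(\Lambda)$.
\end{definition}

The isometries $x\mapsto\pm x+\alpha$ which occur in $g$ are its \emph{branches}. A point is a \emph{singularity} of $g$ if the branches on its two sides differ. We represent the elements of $\IET(\Lambda)$ by right continuous maps, so that this group acts on $\Lambda$.

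\begin{example}
Place the two components of the domain of a linear involution side by side, as the two halves of $\T$. If $1/2$ and the lengths of all subintervals belong to $\Lambda$, the linear involution becomes an element of $\IET^\pm(\Lambda)$.
\end{example}

Let $\varphi$ be an isometry $x\mapsto\pm x+\alpha$ with $\alpha\in\Lambda$, and let $J$ be an arc with endpoints in $\Lambda$ which does not overlap $\varphi(J)$. The \emph{swap} of $J$ along $\varphi$ is the involution equal to $\varphi$ on $J$, to $\varphi^{-1}$ on $\varphi(J)$, and to the identity elsewhere.

\subsection{Thick groups}

\begin{definition}[Thick group]\label{defThick}
The group $\Lambda$ is \emph{thick} if there is $a\in(0,1/2)$ such that, for all small enough $\delta$, every arc of length $\delta$ contains some $x\in\Lambda$ with $|x|\le\delta^{-a}$.
\end{definition}

The condition does not depend on the generators, and it passes to larger finitely generated groups.

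For a real number $N\ge1$, let $\nu_N$ be the law of $\sum n_j\alpha_j$, where the $n_j$ are independent and uniform in $\Z\cap[-N,N]$. Comparing a box with its translate, we obtain
\begin{equation}\label{eqShift}
\Big|\int\varphi(x+v)\,d\nu_N(x)-\int\varphi(x)\,d\nu_N(x)\Big|\le\frac{|v|}{N}
\end{equation}
for every $v\in\Lambda$ and every $\varphi:\Lambda\to[0,1]$.

\begin{lemma}\label{lemmaThick}
Assume that there are $b\in(0,1/2)$ and $c>0$ such that $\max_j\mathrm{dist}(k\alpha_j,0)\ge ck^{-b}$ for all $k\ge1$. Then $\Lambda$ is thick.
\end{lemma}

\begin{proof}
Fix $b<a'<a<1/2$ and an integer $m$ with $(a'-b)m>1$. Given an arc of length $\delta$, let $\varphi\ge0$ be a rescaled smooth bump function of integral $1$ supported in it. Then $|\hat\varphi(k)|=O((1+\delta|k|)^{-m-2})$. Put $N=\delta^{-a'}$. The Fourier transform of $\nu_N$ is a product of normalized Dirichlet kernels, so for $k\ne0$,
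\[
|\hat\nu_N(k)|=O(|k|^b/N)=O\big(\delta^{a'-b}(1+\delta|k|)\big).
\]
Hence $\int\varphi\,d\nu_N^{*m}=1+O(\delta^{(a'-b)m-1})$, which is positive for small $\delta$. The arc thus contains an element of length at most $mdN\le\delta^{-a}$.
\end{proof}

\begin{example}\label{exampleThick}
For $d\ge3$, the Borel--Cantelli lemma shows that the hypothesis of Lemma~\ref{lemmaThick} holds with $b=2/5$ for almost every $(\alpha_1,\ldots,\alpha_d)$. It holds with $b=1/3$ for $(2^{1/4},2^{1/2},2^{3/4})$, since these numbers form with $1$ a basis of a real quartic field, and such a triple is badly approximable \cite[Chapter~II]{Schmidt}.
\end{example}

\subsection{Rigid sets}

Relative property~(T) for subsets was introduced by Cornulier~\cite{Cornulier06}. A unit vector $\xi$ of a unitary representation $\pi$ is \emph{$(Q,\zeta)$-invariant} if $\|\pi(g)\xi-\xi\|\le\zeta$ for all $g\in Q$.

\begin{definition}[Rigid set]
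A subset $X$ of a discrete group $\Gamma$ has \emph{relative property~(T)}, or is \emph{rigid}, if for every $\theta>0$ there are a finite set $Q\subset\Gamma$ and $\zeta>0$ such that, in any unitary representation, every $(Q,\zeta)$-invariant unit vector is $(X,\theta)$-invariant.
\end{definition}

Finite sets are rigid, and so are subsets, finite unions and finite products of rigid sets. A set which is rigid in a subgroup is rigid in the whole group.

Let $\Gamma$ act by affine isometries on a Hilbert space, let $o$ be a point and put $\psi(g)=\|go-o\|^2$. Then $\psi$ is bounded on every rigid set $X$. Indeed, by Schoenberg's theorem $e^{-t\psi(g)}=\langle\pi_t(g)\xi_t,\xi_t\rangle$ for some unitary representation $\pi_t$ and unit vector $\xi_t$. For small $t>0$ this vector is $(X,1)$-invariant, which means that $e^{-t\psi}\ge1/2$ on $X$.

A discrete group has the \emph{Haagerup property} if the constant $1$ is a pointwise limit of normalized positive definite functions vanishing at infinity. For countable groups, this is equivalent to the existence of a proper affine isometric action on a Hilbert space~\cite{CCJJV}. In such a group every rigid set is finite.

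\section{Colourings and tests}\label{sectionTests}

From now on $\Lambda$ is thick. In this section, we state the result on random colourings and set up the notation for its proof.

\subsection{Colourings}

A \emph{colouring} is an element $c$ of $\{0,1\}^\Lambda$. The group $\IET(\Lambda)$ acts on colourings by $(gc)(x)=c(g^{-1}x)$. For probability measures we use the distance $\|\mu-\mu'\|=\sup_A|\mu(A)-\mu'(A)|$.

\begin{theorem}\label{theoremFlat}
For every $\theta>0$ there are a finite set $S\subset\IET(\Lambda)$ and $\zeta>0$ with the following property. If $\mu$ is a Borel probability measure on $\{0,1\}^\Lambda$ such that $\|s\mu-\mu\|\le\zeta$ for all $s\in S$, then
\[
\big|\mu\{c(p)=1\}-\mu\{c(q)=1\}\big|\le\theta\quad\text{for all }p,q\in\Lambda.
\]
\end{theorem}

\subsection{Scales}

Let $a$ be as in Definition~\ref{defThick}, and fix $C$ with $2<C<1/a$. For an integer $M\ge100$, put $\lambda=3\sqrt{(\log M)/M}<1$ and define $\gamma$ by $\lambda=(3M)^{-\gamma}$. Since $\gamma\to1/2$ as $M\to\infty$, we may fix $M$ such that $\gamma C>1$. We then fix $\eps\in(0,1)$ and $\beta>0$, in this order, such that
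\begin{equation}\label{eqConstants}
\eps C+(1+\eps)Ca\le1-\eps,\qquad\gamma(\eps C-2\beta)>\eps.
\end{equation}
Finally we put
\[
\eta=M^{-3},\qquad\kappa=\frac{\eta}{100M(M+1)^{3M}}.
\]
The constants implied by $O(\cdot)$ depend only on these numbers and on $\alpha_1,\ldots,\alpha_d$. The number $N_0$ below is assumed to be large in terms of the same data.

For $l\ge0$, put
\[
N_l=N_0^{(1+\eps)^l},\quad\delta_l=N_l^{-C},\quad P_l=\lfloor N_l^{\eps C}/2\rfloor,\quad\tau_l=(\log N_l)^{-1/16}.
\]
Note that $\sum_l\tau_l=O(\tau_0)$. We write $\E_l$ and $\PP_l$ for expectation and probability when $x$ has law $\nu_{N_l}$.

By thickness, we may choose $y_l\in\Lambda\cap[\delta_{l+1},2\delta_{l+1})$ with $|y_l|\le\delta_{l+1}^{-a}$. By~\eqref{eqConstants},
\begin{equation}\label{eqStep}
P_l\,y_l\le\delta_l,\qquad P_l\,|y_l|\le N_l^{1-\eps}.
\end{equation}
Thus, by~\eqref{eqShift}, replacing $x$ by $x+iy_l$ with $|i|\le P_l$ changes any probability $\PP_l$ by at most $N_l^{-\eps}$. We refer to this fact as \emph{stationarity}.

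Thickness also allows us to choose, for each $v\in\Lambda$, an element $[v]_l\in\Lambda$ with
\begin{equation}\label{eqRound}
[v]_l\in[0,\delta_{l+1}),\qquad\big|[v]_l-v\big|\le N_l^{1-\eps}.
\end{equation}
We fix a point $p\in\Lambda$ and put $p_l=[p]_l$. All estimates will be uniform in $p$.

\begin{lemma}\label{lemmaArc}
An arc of length $\delta_l$ has $\nu_{N_l}$-measure $O(N_l^{-\eps/2})$.
\end{lemma}

\begin{proof}
It suffices to treat half-open arcs. Choose $v\in\Lambda\cap[\delta_l,2\delta_l)$ with $|v|\le\delta_l^{-a}\le N_l^{1-\eps}$, and put $n=\lfloor N_l^{\eps/2}\rfloor$. The translates of the arc by $iv$, for $0\le i<n$, are disjoint, so one of them has measure at most $1/n$. By~\eqref{eqShift}, the arc has measure at most $1/n+nN_l^{-\eps}$.
\end{proof}

\subsection{Tests}

A \emph{rule} with \emph{window} $I\subset(-1/2,1/2)$ is a function of a colouring $c$ and a point $x\in\Lambda$ of the form $\varphi(c(x+v_1),\ldots,c(x+v_n))$, with $v_1,\ldots,v_n\in\Lambda\cap I$. No bound is imposed on the word lengths of the $v_i$. We omit $c$ from the notation when it is fixed.

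\begin{definition}[Test]
A \emph{test} of level $l$ is a triple $t=(V^-,V^+,L)$, where $V^-$ and $V^+$ are rules with windows $[-\delta_l,0)$ and $[0,\delta_l)$ whose values are probability vectors in $\R^3$, and $L$ is an integer with $1\le L\le N_l^{2\beta}$.
\end{definition}

One may think that each side of $x$ chooses one of three labels. The two labels agree with probability $m_t(x)=\langle V^-(x),V^+(x)\rangle$.

\begin{definition}[Score]
For a test $t$ of level $l$, put $D_t(x)=m_t(x)+\kappa\,c(x+p_l)$. The \emph{score} of $t$ on the colouring $c$ is
\[
\Score(t,c)=\E_l\min\Big(1,\frac1L\sum_{i=0}^{L-1}D_t(x+iy_l)\Big)-\max\Big(\frac12,\ \max_{1\le j\le3}\E_lV^+_j(x)\Big).
\]
\end{definition}

A positive score means either that the colour $1$ is present around $p$, or that the labels on the two sides of a point agree more often than those of two independent points.

\begin{example}\label{exampleTrivial}
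The \emph{trivial test} of level $l$ is given by $V^-=V^+=(\frac12,\frac12,0)$ and $L=1$. Its score is $\kappa\rho_l(c)$, where $\rho_l(c)=\E_l\,c(x+p_l)$.
\end{example}

\section{Change of scale}\label{sectionScale}

In this section, we prove that a test can be replaced by a test of the next lower level at a small cost, and that few candidates have to be considered.

\begin{proposition}\label{propDescent}
For every test $t$ of level $l+1$, there is a finite set $\FF(t)$ of tests of level $l$ such that $\log\Card\FF(t)\le(\log N_l)^2$ and, for every colouring $c$,
\[
\max_{t'\in\FF(t)}\Score(t',c)\ge\min\big(\Score(t,c),\kappa\big)-O(\tau_l).
\]
\end{proposition}

We fix $t=(V^-,V^+,L')$ and write $N,P,y,\tau,\E,\PP$ for $N_l,P_l,y_l,\tau_l,\E_l,\PP_l$. We also put $R=N_{l+1}$, $\delta=\delta_{l+1}$ and $n_0=\lceil\tau^{-2}\rceil$.

\subsection{Frames and averages}\label{subsectionFrames}

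A \emph{frame} is an element $z\in\Lambda\cap(-\delta,2\delta)$ with $|z|\le(d+3)R$. Let $\omega$ be the law of $[v]_l+iy_{l+1}$, where $v$ has law $\nu_R$ and $i$ is independent and uniform in $\{0,\ldots,L'-1\}$. Put $e=p_l-p_{l+1}$, and let $\bar\omega$ be the average of $\omega$ and of the two Dirac masses at $0$ and at $e$. By~\eqref{eqStep} and~\eqref{eqRound}, $\bar\omega$ is supported on frames of length at most $(d+2)R$.

Consider the rule with window $[-\delta,\delta)$ given by
\[
W(x)=\big(m_t(x),V_1^+(x),V_2^+(x),V_3^+(x),c(x+p_{l+1})\big)\in[0,1]^5.
\]
Let $\widehat W$ be obtained by rounding each coordinate down to a multiple of $1/\lceil N\rceil$. We use the maximum norm on $\R^5$. For each power of two $L\in[N^\beta,N^{2\beta}]$, put
\[
A\varphi(x)=\frac1L\sum_{i=0}^{L-1}\varphi(x+iy),\qquad f(x)=\frac1L\sum_{i=2}^{L-3}\widehat W(x+iy).
\]
Then $\|f-AW\|\le4/L+1/N$. Since $y\ge\delta$, the rule $x\mapsto f(x+z)$ has window $[0,Ly)$ for every frame $z$.

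Put $L_k=(3M)^kL$ and let $k_0$ be the largest integer with $L_{k_0}\le P$. Let $X_0$ be one of the five coordinates of $f$. For $k<k_0$, let $X_{k+1}(x)$ be the median of the three numbers
\[
\frac1M\sum_{i=jM}^{jM+M-1}X_k(x+iL_ky),\qquad j=0,1,2.
\]
For every frame $z$, the rule $x\mapsto X_k(x+z)$ has window $[0,L_ky)$.

\begin{definition}[Simple event]
A \emph{condition} is a statement $X_k(x+z+iy)\in I$ or $X_k(x+z+iy)\notin I$, where $I$ is an interval, $z$ is a frame, $k\le k_0$ and $i\in\Z$. It is a \emph{left} condition if $-P\le i\le-L_k$, and a \emph{right} condition if $0\le i\le P-L_k$. A left (resp.\ right) \emph{simple event} is a conjunction of at most $n_0$ left (resp.\ right) conditions.
\end{definition}

By~\eqref{eqStep}, the indicators of left and right simple events are rules with windows $[-\delta_l,0)$ and $[0,\delta_l)$. The values of $X_k$ are multiples of $1/(\lceil N\rceil LM^k)$ in $[0,1]$. Therefore, counting all choices of $L$ and of $X_0$, there are $N^{O(1)}$ distinct left or right conditions and $N^{O(n_0)}$ simple events.

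Nothing so far depends on the colouring. We now fix $c$, and we choose $L$ according to the following lemma.

\begin{lemma}\label{lemmaGap}
There is a power of two $L\in[N^\beta,N^{2\beta}]$ such that, for all $|i|\le L$,
\begin{equation}\label{eqGap}
\int\E\,\|f(x+z+iy)-f(x+z)\|\,d\bar\omega(z)=O(\tau^8).
\end{equation}
\end{lemma}

\begin{proof}
Let $H=L^2(\bar\omega;\R^5)$, with its Hilbert norm, and define $F:\Lambda\to H$ by $F(x)=(W(x+z))_z$. The vector $\psi=\sqrt{\nu_N}\,F$ of $\ell^2(\Lambda;H)$ satisfies $\|\psi\|^2\le5$. Let $U$ be the translation by $y$, which is unitary, and let $\sigma$ be the spectral measure of $\psi$ on $[-1/2,1/2]$. For $|i|\le L$,
\[
\|(U^i-1)A\psi\|^2\le\int\min\Big(2\pi L|s|,\frac1{L|s|}\Big)^2d\sigma(s).
\]
The sum of the integrands over all powers of two $L$ is bounded by an absolute constant. Hence the right side is $O(1/\log N)=O(\tau^{16})$ for some $L$ in the given range. For $|i|\le2L$, stationarity gives
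\[
\|U^i\psi-\sqrt{\nu_N}\,U^iF\|^2\le5\|U^i\nu_N-\nu_N\|_{\ell^1}=O(N^{-\eps}).
\]
Thus $\E\|AF(x+iy)-AF(x)\|_H^2=O(\tau^{16})$, and~\eqref{eqGap} follows by the Cauchy--Schwarz inequality.
\end{proof}

We distinguish two cases, according to whether or not
\begin{equation}\label{eqIndep}
\big|\PP(E^-\cap E^+)-\PP(E^-)\PP(E^+)\big|\le4\kappa
\end{equation}
for every left simple event $E^-$ and every right simple event $E^+$.

\subsection{The correlated case}\label{subsectionCorrelated}

Suppose that~\eqref{eqIndep} fails for some $E^-,E^+$. Let $q^\pm\in[0,1]$ be multiples of $1/\lceil N\rceil$ within $1/N$ of $\PP(E^\pm)$. Put $b^+=1_{E^+}-q^+$ and $b^-=\pm(1_{E^-}-q^-)$, with the sign chosen so that $\E(b^-b^+)\ge4\kappa-N^{-2}$. Consider the test
\begin{equation}\label{eqReset}
t'=\Big(\big(\tfrac{1+b^-}2,\tfrac{1-b^-}2,0\big),\ \big(\tfrac{1+b^+}2,\tfrac{1-b^+}2,0\big),\ 1\Big).
\end{equation}
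We have $\min(1,D_{t'})\ge m_{t'}=(1+b^-b^+)/2$ and $|\E b^+|\le1/N$. Hence
\[
\Score(t',c)\ge2\kappa-1/N\ge\kappa.
\]

\subsection{Concentration}

Until the end of Section~\ref{subsectionRelabel} we assume~\eqref{eqIndep}. Our aim is to show that $f(x+z)$ hardly depends on $z$, for most $x$.

\begin{lemma}\label{lemmaConcentration}
Let $Y$ be a real valued rule such that, for every $r$, the events $\{Y(x-Ly)\le r\}$ and $\{Y(x)\le r\}$ are respectively left and right simple events. Then $Y(x)$ lies with probability at least $1-\eta$ in an interval of length at most $8\eta^{-1}\E|Y(x)-Y(x-Ly)|$.
\end{lemma}

\begin{proof}
Put $\Phi(r)=\PP(Y(x)\le r)$. Let $r_-$ and $r_+$ be the least numbers such that $\Phi(r_-)\ge\eta/2$ and $\Phi(r_+)\ge1-\eta/2$. Then $Y(x)\in[r_-,r_+]$ with probability at least $1-\eta$. For $r_-\le r<r_+$, stationarity and~\eqref{eqIndep} give
\[
\PP\big(Y(x-Ly)\le r<Y(x)\big)\ge\Phi(r)(1-\Phi(r))-5\kappa\ge\eta/8.
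\]
It remains to integrate over $r$.
\end{proof}

\begin{lemma}\label{lemmaContraction}
Let $z$ be a frame, let $k<k_0$, and let $I$ be a closed interval of length $s>0$ with $\PP(X_k(x+z)\in I)\ge1-\eta$. There is a closed interval $I'\subset I$ of length $\lambda s$ with $\PP(X_{k+1}(x+z)\in I')\ge1-\eta$.
\end{lemma}

\begin{proof}
Partition $I$ into intervals $I_1,\ldots,I_M$ of length $s/M$, and put $I_0=\R\setminus I$. For $0\le i<3M$, let $T_i$ be the index $j$ such that $X_k(x+z+iL_ky)\in I_j$.

Consider an event $\{T_0=j_0,\ldots,T_n=j_n\}$ with $n<3M\le n_0$. When $x$ is replaced by $x-nL_ky$, the first $n$ conditions become left conditions and the last one is a right condition. By stationarity and~\eqref{eqIndep}, its probability is within $5\kappa$ of
\[
\PP(T_0=j_0,\ldots,T_{n-1}=j_{n-1})\,\PP(T_0=j_n).
\]
By induction, the law of $(T_i)_{i<3M}$ is within $15M\kappa(M+1)^{3M}\le\eta/2$ of the law of $3M$ independent copies of $T_0$.

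Let $w_j$ be the midpoint of $I_j$ for $j\ge1$, let $w_0$ be any point of $I$, and put $w=\E\,w_{T_0}$. Call one of the three blocks of $M$ indices \emph{regular} if it contains no $i$ with $T_i=0$ and if the mean of the $w_{T_i}$ over the block is within $s\sqrt{(\log M)/M}$ of $w$. For independent copies, Hoeffding's inequality~\cite{Hoeffding} shows that a block is irregular with probability at most $M\eta+2M^{-2}=3M^{-2}$. Two or more blocks are then irregular with probability at most $27M^{-4}\le\eta/2$.

For the actual variables $T_i$, at least two blocks are therefore regular with probability at least $1-\eta$. The mean of $X_k(x+z+iL_ky)$ over a regular block lies in $I$ and within $\lambda s/2$ of $w$. When two of three numbers lie in an interval, so does their median. We may thus take for $I'$ any closed subinterval of $I$ of length $\lambda s$ containing $I\cap[w-\lambda s/2,w+\lambda s/2]$.
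\end{proof}

We now consider the rule, with window $[0,Ly)$,
\[
h(x)=\int\|f(x+z)-f(x)\|\,d\bar\omega(z).
\]

\begin{lemma}\label{lemmaFlat}
One has $\PP(h(x)>\tau)\le1/2$.
\end{lemma}

\begin{proof}
Fix a coordinate $X_0$ of $f$. We first find a value common to all frames. Starting from $[0,1]$ and applying Lemma~\ref{lemmaContraction} $k_0$ times, we obtain for each frame $z$ an interval $J_z$ of length $\lambda^{k_0}$ with $\PP(X_{k_0}(x+z)\in J_z)\ge1-\eta$. If $|z-z'|\le N/2$, then $\PP(X_{k_0}(x+z')\in J_z)\ge1/2-\eta$ by~\eqref{eqShift}, so $J_z$ meets $J_{z'}$.

Every $z$ in the support of $\bar\omega$ is joined to $0$ by a chain of $O(N^\eps)$ frames with steps of length at most $N/2$. To see this, cut a shortest word for $z$ into $O(R/N)$ pieces of length at most $N/4$, and replace each intermediate sum $v$ by $[v]_l$. Moreover, the maximality of $k_0$ gives
\[
\lambda^{k_0}\le(3ML/P)^\gamma=O\big(N^{-\gamma(\eps C-2\beta)}\big).
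\]
By~\eqref{eqConstants}, $N^\eps\lambda^{k_0}$ is bounded by a negative power of $N$. So if we fix $w\in J_0$, the interval $J_z$ lies within $\tau^6$ of $w$ for every $z$ in the support of $\bar\omega$.

Call a frame $z$ in this support \emph{good} if $\E|X_0(x+z)-X_0(x+z-Ly)|\le\tau^6$. By~\eqref{eqGap}, the other frames have $\bar\omega$-measure $O(\tau^2)$. For a good frame $z$, Lemma~\ref{lemmaConcentration} gives a closed interval of length $8\tau^6/\eta$ which contains $X_0(x+z)$ with probability at least $1-\eta$. By Lemma~\ref{lemmaContraction}, it also contains $X_{k_0}(x+z)$ with probability at least $1-\eta$, so it meets $J_z$. Hence
\begin{equation}\label{eqOneFrame}
\PP\big(|X_0(x+z)-w|\le9\tau^6/\eta\big)\ge1-\eta.
\end{equation}

We next treat many frames at once. Let $z_1,\ldots,z_{n_0}$ be good frames, and put $Y_n(x)=\max_{i\le n}|X_0(x+z_i)-w|$ and $r=9n_0\tau^6/\eta$. We claim that $\PP(Y_n\le nr)\ge1-\eta$ for $1\le n\le n_0$. For $n=1$ this follows from~\eqref{eqOneFrame}. If it holds for some $n<n_0$, then $\PP(Y_{n+1}\le nr)\ge1-2\eta$ by~\eqref{eqOneFrame}. On the other hand, Lemma~\ref{lemmaConcentration} applies to $Y_{n+1}$, and $\E|Y_{n+1}(x)-Y_{n+1}(x-Ly)|\le n_0\tau^6$. So $Y_{n+1}$ lies with probability at least $1-\eta$ in an interval of length at most $r$. This interval must meet $[0,nr]$, which proves the claim.

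Let $q(x)$ be the probability that $|X_0(x+z)-w|>n_0r$ when $z$ has law $\bar\omega$ conditioned on being good. Choosing $z_1,\ldots,z_{n_0}$ independently with this law, we deduce from the claim that $\E\big[(1-q(x))^{n_0}\big]\ge1-\eta$. Since $(1-\tau^2)^{n_0}\le1/2$, we get $\PP(q(x)>\tau^2)\le2\eta$. As $n_0r=O(\tau^2)$, it follows that
\[
\int|X_0(x+z)-w|\,d\bar\omega(z)=O(\tau^2)
\]
with probability at least $1-2\eta$. This integral is at least $|X_0(x)-w|/3$. Applying the result to the five coordinates, we obtain $h(x)=O(\tau^2)$, and thus $h(x)\le\tau$, with probability at least $1-10\eta\ge1/2$.
\end{proof}

\subsection{Relabelling}\label{subsectionRelabel}

We now give a new label to the points where $h$ is large. For $r\in[\tau,2\tau]$, let $u(x)$ be the indicator of $\{h(x)>r\}$, and put
\[
\Delta(x)=\frac1L\Card\{i\mid-L\le i<L,\ u(x+iy)\ne u(x)\}.
\]
By~\eqref{eqGap}, we have $\E|h(x+iy)-h(x)|=O(\tau^8)$ for $|i|\le L$. The average of $\E\Delta$ over $r\in[\tau,2\tau]$ is thus $O(\tau^7)$, and we may fix $r$ such that $\E\Delta=O(\tau)$.

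Put $u^+(x)=u(x)$ and $u^-(x)=u(x-Ly)$, and consider the probability vectors in $\R^4$
\[
\widetilde V^\pm=\big((1-u^\pm)V^\pm,\ u^\pm\big).
\]
They are rules with windows $[-\delta_l,0)$ and $[0,\delta_l)$. Select two coordinates of $\widetilde V^+$ with the smallest expectations, and replace them by their sum, both in $\widetilde V^-$ and in $\widetilde V^+$. Together with $L$, this defines a test $t'$ of level $l$.

\begin{lemma}\label{lemmaRelabel}
One has $\Score(t',c)\ge\Score(t,c)-O(\tau)$.
\end{lemma}

\begin{proof}
We use two observations. First, if $u(x)=0$, then $h(x)\le2\tau$, so that
\begin{equation}\label{eqThree}
AW(x),\quad AW(x+e),\quad\int AW(x+z)\,d\omega(z)\quad\text{differ by }O(\tau).
\end{equation}
Second, let $x$ and $v$ be independent with laws $\nu_N$ and $\nu_R$, and let $0\le i<L$. Then the law of $x+[v]_l+iy$ is within $O(N^{-\eps})$ of $\nu_R$. Indeed, \eqref{eqShift} for $\nu_N$ allows us to replace $[v]_l+iy$ by $v$, and~\eqref{eqShift} for $\nu_R$ then allows us to remove $x$. By stationarity at level $l+1$, the same holds for $x+z+iy$ when $z$ has law $\omega$.

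Consider the second term of the score. For $j\le3$, stationarity and the two observations give
\begin{align*}
\E\widetilde V_j^+&\le\E\big[(1-u)\,AV_j^+\big]+\E\Delta+N^{-\eps}\\
&\le\E\int AV_j^+(x+z)\,d\omega(z)+O(\tau)=\E_{l+1}V_j^++O(\tau).
\end{align*}
We have $\E\widetilde V_4^+\le1/2$ by Lemma~\ref{lemmaFlat}. The merged coordinate also has expectation at most $1/2$, since the four expectations add up to $1$. So the term subtracted in the score increases by at most $O(\tau)$.

Consider now the first term. Merging coordinates does not decrease the scalar product, so $m_{t'}\ge(1-u^-)(1-u^+)m_t+u^-u^+$. Put $D(x)=m_t(x)+\kappa\,c(x+p_l)$. If $0\le i<L$ and $u^-(x+iy)=u^+(x+iy)=u(x)$, then
\[
D_{t'}(x+iy)\ge u(x)+(1-u(x))D(x+iy).
\]
Since $D_{t'}\ge0$ and $D\le2$, we obtain $AD_{t'}\ge u+(1-u)AD-2\Delta$. If $u(x)=0$, then~\eqref{eqThree} and the equality $p_l=p_{l+1}+e$ give
\[
AD(x)=\int AD_t(x+z)\,d\omega(z)+O(\tau).
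\]
Whatever the value of $u(x)$, we thus have
\[
\min\big(1,AD_{t'}(x)\big)\ge\min\Big(1,\int AD_t(x+z)\,d\omega(z)\Big)-2\Delta(x)-O(\tau).
\]
Put $\bar D(x)=\frac1{L'}\sum_{i=0}^{L'-1}D_t(x+iy_{l+1})$. The last integral is the average of $\bar D(x+[v]_l+iy)$ over $v$ and over $0\le i<L$. By the concavity of $\min(1,\cdot)$ and the second observation,
\[
\E\min(1,AD_{t'})\ge\E_{l+1}\min(1,\bar D)-O(\tau),
\]
which is the required bound for the first term.
\end{proof}

\subsection{The set of candidates}

\begin{proof}[Proof of Proposition~\ref{propDescent}]
Let $\FF(t)$ consist of the following tests, for all powers of two $L\in[N^\beta,N^{2\beta}]$. We take the tests~\eqref{eqReset}, for all choices of $E^\pm$, of $q^\pm$ and of the sign. We also take the tests of Section~\ref{subsectionRelabel}, for all choices of $r$ and of the two merged coordinates. This set does not depend on $c$.

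There are $N^{O(n_0)}$ tests of the first kind. For a given $L$, the values of $h$ are rational numbers in $[0,1]$ with a common denominator $N^{O(1)}$, so there are $N^{O(1)}$ tests of the second kind. Thus $\log\Card\FF(t)=O((\log N)^{9/8})$, which is at most $(\log N)^2$. The bound on the score follows from Section~\ref{subsectionCorrelated} when~\eqref{eqIndep} fails, and from Lemma~\ref{lemmaRelabel} when it holds.
\end{proof}

\section{Almost invariant measures}\label{sectionMeasures}

In this section, we prove Theorem~\ref{theoremFlat}. The best test in $\FF(t)$ may change abruptly with the colouring, so we choose tests at random, using the exponential mechanism of~\cite{MT}. We write $o(1)$ for a quantity which tends to $0$ as $N_0\to\infty$, uniformly in all other variables, including $p$ and the integer $K$ below.

\subsection{Random tests}

Fix $K\ge1$ and a colouring $c$. Let $t_K$ be the trivial test of level $K$. For $l=K-1,\ldots,0$, choose $t_l\in\FF(t_{l+1})$ with probability proportional to
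\[
\exp\big((\log N_l)^3\Score(t_l,c)\big).
\]
Let $\Pi_c$ be the law of $t_0$. For $x,x'\in\Lambda$, put
\[
H(c;x,x')=\sum_{t=(V^-,V^+,L)}\Pi_c(t)\,\langle V^-(c,x),V^+(c,x')\rangle\in[0,1].
\]
This quantity depends on finitely many coordinates of $c$.

\begin{lemma}\label{lemmaChain}
If $x$ and $x'$ are independent with law $\nu_{N_0}$, then for every colouring $c$,
\[
\kappa\big(\rho_K(c)-\rho_0(c)\big)\le\E\big[H(c;x,x)-H(c;x,x')\big]+o(1).
\]
\end{lemma}

\begin{proof}
For a law on a finite set with weights proportional to $e^{g}$, the number $\log\sum e^{g}$ is the sum of the mean of $g$ and of the entropy. So the mean of $g$ is at least $\max g$ minus the logarithm of the cardinality. Given $t_{l+1}$, the expected score of $t_l$ is therefore within $1/\log N_l$ of the best score in $\FF(t_{l+1})$.

By Proposition~\ref{propDescent}, the expectation of $\min(\Score(t_l,c),\kappa)$ decreases by at most $O(\tau_l)$ from level $l+1$ to level $l$. At level $K$ it equals $\kappa\rho_K(c)$, by Example~\ref{exampleTrivial}. Hence the expected score of $t_0$ is at least $\kappa\rho_K(c)-O(\tau_0)$.

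For any test $t$ of level $0$, we have $\langle\E_0V^-,\E_0V^+\rangle\le\max_j\E_0V_j^+$. By stationarity,
\[
\Score(t,c)\le\E_0m_t+\kappa\rho_0(c)-\langle\E_0V^-,\E_0V^+\rangle+O(N_0^{-\eps}).
\]
We conclude by averaging with respect to $\Pi_c$.
\end{proof}

\subsection{Cutting and regluing}

Fix $w\in\Lambda\cap[\delta_0,2\delta_0)$. Call a pair $(x,x')$ of points in the support of $\nu_{N_0}$ \emph{separated} if their distance in $\T$ is at least $4\delta_0$. For such a pair, let $s_{x,x'}\in\IET(\Lambda)$ be the swap exchanging $[x,x+w)$ and $[x',x'+w)$.

\begin{lemma}\label{lemmaReglue}
For a separated pair, $H(s_{x,x'}c;x,x)=H(c;x,x')+o(1)$.
\end{lemma}

\begin{proof}
Put $s=s_{x,x'}$. Let $\varphi$ be a rule with values in $[0,1]$ and window $[-2\delta_l,2\delta_l)$. We have $\varphi(sc,sv)=\varphi(c,v)$ unless $v$ is within $2\delta_l$ of one of the four singularities of $s$. By Lemma~\ref{lemmaArc},
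\[
\big|\E_l\varphi(sc,\cdot)-\E_l\varphi(c,\cdot)\big|\le O(N_l^{-\eps/2})+\sum_{v\in\Lambda}\big|\nu_{N_l}(sv)-\nu_{N_l}(v)\big|.
\]
The last sum is also $O(N_l^{-\eps/2})$. For $l=0$, this follows from Lemma~\ref{lemmaArc} applied to the support of $s$. For $l\ge1$, the sum is $O(N_0/N_l)$ by~\eqref{eqShift}, because $s$ moves points by $0$ or $\pm(x'-x)$, and $N_0\le N_l^{1/(1+\eps)}$.

Both terms of the score are expressed by such rules. So the score of any test of level $l$ changes by $O(N_l^{-\eps/2})$ when $c$ is replaced by $sc$. The sets $\FF(t)$ do not depend on the colouring. Hence the probability of each sequence $(t_K,\ldots,t_0)$ is multiplied by
\[
\exp\Big(O\Big(\sum_{l\ge0}(\log N_l)^3N_l^{-\eps/2}\Big)\Big)=1+o(1),
\]
and $\|\Pi_{sc}-\Pi_c\|=o(1)$. Finally, $s$ is the identity on $[x-\delta_0,x)$ and translates $[x',x'+\delta_0)$ onto $[x,x+\delta_0)$. Every test of level $0$ thus satisfies $V^-(sc,x)=V^-(c,x)$ and $V^+(sc,x)=V^+(c,x')$.
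\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremFlat}]
Let $S$ consist of the swaps $s_{x,x'}$ and of the rotations by elements of length at most $(d+1)N_0$. This finite set depends neither on $p$ nor on $K$. Assume that $\|s\mu-\mu\|\le\zeta$ for all $s\in S$, and put $\phi(v)=\mu\{c(v)=1\}$.

By Lemma~\ref{lemmaReglue}, for every separated pair,
\[
\int\big(H(c;x,x)-H(c;x,x')\big)\,d\mu(c)\le\zeta+o(1).
\]
The other pairs have probability $o(1)$ by Lemma~\ref{lemmaArc}. Integrating the inequality of Lemma~\ref{lemmaChain}, we obtain
\[
\E_K\phi(x+p_K)-\E_0\phi(x+p_0)\le\zeta/\kappa+o(1).
\]
Exchanging the two colours gives the same bound for the opposite difference.

For $x$ in the support of $\nu_{N_0}$, the rotation by $x+p_0-p$ belongs to $S$. So $\E_0\phi(x+p_0)$ is within $\zeta$ of $\phi(p)$. By~\eqref{eqShift} and~\eqref{eqRound}, $\E_K\phi(x+p_K)-\E_K\phi(x)$ tends to $0$ as $K\to\infty$ with $p$ fixed. Thus, for every $p\in\Lambda$,
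\[
\limsup_{K\to\infty}\big|\E_K\phi(x)-\phi(p)\big|\le\zeta+\zeta/\kappa+o(1).
\]
The right side is at most $\theta/2$ for large $N_0$ and small $\zeta$, independently of $p$. Since $\E_K\phi(x)$ does not depend on $p$, the theorem follows.
\end{proof}

\section{Rigid sets of interval exchanges}\label{sectionMain}

We now pass from random colourings to unitary representations.

\subsection{Double coverings}

Let $\tilde\Lambda$ be the preimage of $\Lambda$ in $\R$. Fix $\ell\in\tilde\Lambda\cap(0,1/2)$ and put $\Lambda'=\tilde\Lambda/\ell\Z$. We identify the circle $\R/\ell\Z$ with $[0,\ell)$.

After rescaling this circle, $\Lambda'$ is thick. Indeed, $\tilde\Lambda$ is generated by $1$ and by the lifts of the $\alpha_j$ to $[0,1)$, and the lift of $x\in\Lambda$ to $[0,1)$ has length at most $2|x|+1$ in these generators. So Theorem~\ref{theoremFlat} applies to $G=\IET(\Lambda')$.

For $g\in G$, let $\hat g\in\IET(\Lambda)$ act as $g$ on each of the two copies $[0,\ell)$ and $[\ell,2\ell)$, and as the identity elsewhere. For a finite union $E\subset[0,\ell)$ of intervals $[x,x')$ with endpoints in $\tilde\Lambda$, let $k_E\in\IET(\Lambda)$ exchange $E$ and $E+\ell$ by translation. The maps $k_E$ form a countable abelian group $B$, in which the product corresponds to the symmetric difference, and $\hat gk_E\hat g^{-1}=k_{gE}$. We write $k_p=k_{[0,p)}$ for $p\in\tilde\Lambda\cap[0,\ell]$.

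\begin{proposition}\label{propLamps}
The infinite set of all the maps $k_p$ is rigid in the group $B\rtimes\hat G$, and thus in $\IET(\Lambda)$.
\end{proposition}

\begin{proof}
Let $\xi$ be a unit vector of a unitary representation $\pi$ of $B\rtimes\hat G$, and let $\sigma$ be its spectral measure on the dual group of $B$. With a character $\chi$ of $B$ we associate the colouring $c_\chi(p)=(1-\chi(k_p))/2$ of $\Lambda'$. Let $\mu$ be the image of $\sigma$ under $\chi\mapsto c_\chi$. Then $\mu\{c(0)=1\}=0$ and
\begin{equation}\label{eqSpectral}
\|\pi(k_p)\xi-\xi\|^2=4\sigma\{\chi(k_p)=-1\}.
\end{equation}

The group $G$ acts on characters by $(g\chi)(k_E)=\chi(k_{g^{-1}E})$. The spectral measure of $\pi(\hat g)\xi$ is $g\sigma$, so $\|g\sigma-\sigma\|\le2\|\pi(\hat g)\xi-\xi\|$.

Let $0=b_0<\cdots<b_n=\ell$ be points of $\tilde\Lambda$ such that $g$ is a translation on each piece $[b_i,b_{i+1})$. Suppose that $\chi(k_{b_i})=1$ for all $i$. For $p\in[b_i,b_{i+1})$, the set $g^{-1}[0,gp)$ is the union of $[b_i,p)$ and of whole pieces. Hence $(g\chi)(k_{gp})=\chi(k_p)$, that is, $c_{g\chi}=gc_\chi$. It follows that
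\[
\|g\mu-\mu\|\le2\|\pi(\hat g)\xi-\xi\|+\frac14\sum_{i=1}^n\|\pi(k_{b_i})\xi-\xi\|^2.
\]

Let $\theta>0$, and let $S\subset G$ and $\zeta$ be given by Theorem~\ref{theoremFlat} for $\theta^2/4$. Let $Q$ consist of $k_\ell$ and of the maps $\hat g$ and $k_{b_i}$ associated with the elements $g\in S$. If $\xi$ is $(Q,\zeta')$-invariant for a small enough $\zeta'\le\theta$, then $\|g\mu-\mu\|\le\zeta$ for all $g\in S$. So $\mu\{c(p)=1\}\le\theta^2/4$ for all $p\in\Lambda'$, and~\eqref{eqSpectral} gives $\|\pi(k_p)\xi-\xi\|\le\theta$.
\end{proof}

\begin{example}
Let $g\in G$ be a fixed rotation. On $[0,2\ell)$, the maps $\hat gk_p$ are the two-point extensions of $g$ studied by Veech~\cite{Veech}. They are the first return maps of linear flows on double coverings of a torus ramified over two points. By Proposition~\ref{propLamps}, they form a rigid set when the second ramification point $p$ varies.
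\end{example}

\subsection{Singularities and rigidity}

Let $\Gamma$ be $\IET(\Lambda)$ or $\IET^\pm(\Lambda)$. A \emph{reversal} along a reflection $\varphi\in\Gamma$ is a map equal to $\varphi$ on a $\varphi$-invariant arc with distinct endpoints in $\Lambda$, and to the identity elsewhere.

\begin{lemma}\label{lemmaSwaps}
For every isometry $\varphi\in\Gamma$, the swaps along $\varphi$ form a rigid subset of $\Gamma$. If $\varphi$ is a reflection, so do the reversals along $\varphi$.
\end{lemma}

\begin{proof}
Suppose first that $I$ is an arc with endpoints in $\Lambda$, shorter than $\ell$ and disjoint from $\varphi(I)$. There is $g\in\Gamma$ which translates $I$ into $[0,\ell)$ and satisfies $g\varphi(x)=g(x)+\ell$ on $I$. Indeed, the parts of the circle which remain to be matched are finite unions of arcs with endpoints in $\Lambda$ and have the same total length. The swap along $\varphi$ of any subarc of $I$ has the form $g^{-1}k_pk_qg$. These swaps thus form a rigid set, by Proposition~\ref{propLamps}.

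In general, partition $\T$ into finitely many arcs $I_j$ with endpoints in $\Lambda$. We take them shorter than $\ell$, and so short that some translate $I_j+z_j$ with $z_j\in\Lambda$ is disjoint from $I_j\cup\varphi(I_j)$. Any swap along $\varphi$ is a product, over $j$, of swaps of arcs $J\subset I_j$. The swap of such an arc is $ss's$, where $s$ exchanges $J$ with $J+z_j$ and $s'$ exchanges $J+z_j$ with $\varphi(J)$. Both $s$ and $s'$ are covered by the first case.

Finally, an arc invariant under a reflection is centred at one of its two fixed points. Two reversals with the same centre differ by a swap along $\varphi$.
\end{proof}

We come to the main result.

\begin{theorem}\label{theoremMain}
Let $\Lambda$ be a thick subgroup of $\T$ and let $\Gamma$ be $\IET(\Lambda)$ or $\IET^\pm(\Lambda)$. Let $X\subset\Gamma$ be a set whose elements have all their branches in a fixed finite set. Then $X$ has relative property~(T) in $\Gamma$ if and only if the number of singularities is bounded on $X$.
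\end{theorem}

\begin{proof}
Each $x\in\Lambda$ has two \emph{sides} $x^-$ and $x^+$, namely the germs of arcs to its left and to its right. The group $\Gamma$ permutes the sides. A point is not a singularity of $g$ exactly when $g$ maps its two sides to the two sides of a single point.

Necessity follows from a known construction (see~\cite{DFG,Cornulier21}). Let $\mathcal P$ be the set of unordered pairs of sides, and let $\mathcal D\subset\mathcal P$ be the set of pairs $\{x^-,x^+\}$. Then $g\mapsto1_{g\mathcal D}-1_{\mathcal D}$ is a cocycle with values in $\ell^2(\mathcal P)$, whose squared norm is twice the number of singularities of $g$. It defines an affine isometric action, so this number is bounded on rigid sets.

For the converse, let $X(n,r)$ be the set of $g\in\Gamma$ whose branches $x\mapsto\pm x+\alpha$ all satisfy $|\alpha|\le r$, and which have at most $n$ singularities of word length greater than $r$. It suffices to show that $X(n,r)$ is rigid for all $n\ge0$ and $r\ge1$. We use induction on $n$. The sets $X(0,r)$ are finite.

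Let $n\ge1$. Fix a finite set $F\subset\Lambda$ which meets every open arc of length $\min\{\mathrm{dist}(z,0)\mid z\ne0,\ |z|\le2r\}$. Let $g\in X(n,r)$ have a singularity $x$ with $|x|>r$. Let $\varphi_1$ be the branch of $g$ on $x^-$. Let $v$ be the side such that $g(v)=\varphi_1(x^+)$, let $\varphi_2$ be the branch of $g$ on $v$, and put $\varphi=\varphi_2^{-1}\varphi_1$. Then $\varphi(x^+)=v$, and the constant term of $\varphi$ has length at most $2r$.

The side $v$ is neither $x^-$ nor $x^+$, so it is a side of a point $x'\ne x$. This point is a singularity of $g$, because $g(v)$ is paired with $g(x^-)$. If $\varphi$ is a rotation, let $s$ be the swap along $\varphi$ of an arc $(x,b)$ with $b\in F$, chosen so that $[x,b]$ is disjoint from its image. If $\varphi$ is a reflection, let $s$ be the reversal along $\varphi$ of the arc $(x,x')$. In both cases $s$ fixes $x^-$ and maps $x^+$ to $v$, so $x$ is not a singularity of $gs$.

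Every singularity of $gs$ is either $x'$, or one of $b$ and $\varphi(b)$ in the first case, or the image under $s$ of a singularity of $g$ other than $x$ and $x'$. The map $s$ increases word lengths by at most $2r$. Put $r'=3r+\max_{b\in F}|b|$. If $|x'|>r$, the two singularities $x,x'$ of length greater than $r$ have been replaced by at most one. If $|x'|\le r$, the singularity $x$ has been removed. In both cases $gs\in X(n-1,r')$.

There are finitely many possibilities for $\varphi$, so $s$ ranges over a rigid set by Lemma~\ref{lemmaSwaps}. Since $g=(gs)s$, the set $X(n,r)$ is rigid.
\end{proof}

For the last statement we use a theorem of Ozawa \cite[Theorem~A]{Ozawa}: an amenable normal subgroup of a weakly amenable discrete group carries a mean which is invariant both under translations and under conjugation by the whole group.

\begin{corollary}\label{corollaryHaagerup}
Let $\Lambda$ be thick. No discrete group containing $\IET(\Lambda)$ has the Haagerup property or is weakly amenable. This applies in particular to $\IET$. If moreover $\Lambda$ is torsion-free, the derived subgroup of $\IET(\Lambda)$ is a finitely generated simple group without the Haagerup property.
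\end{corollary}

\begin{proof}
Both properties pass to subgroups, so it suffices to consider $B\rtimes\hat G$. This group contains an infinite rigid set by Proposition~\ref{propLamps}, and hence does not have the Haagerup property.

Suppose that it is weakly amenable. By Ozawa's theorem, its action on $B$ by translations and conjugations has an invariant mean, so its representation on $\ell^2(B)$ has almost invariant vectors. By Proposition~\ref{propLamps}, some unit vector $\xi\in\ell^2(B)$ satisfies $\|k_p\xi-\xi\|\le1$ for all $p$. This is impossible, because $\langle k\xi,\xi\rangle$ tends to $0$ as $k$ leaves the finite subsets of $B$.

Thick groups exist by Example~\ref{exampleThick}, which gives the statement on $\IET$. When $\Lambda$ is torsion-free, the derived subgroup of $\IET(\Lambda)$ is simple and finitely generated by~\cite{CJN}. It cannot have the Haagerup property, since this property passes from a normal subgroup with amenable quotient to the whole group \cite[Section~6.1]{CCJJV}.
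\end{proof}

We end with an example showing that the hypothesis on branches cannot be omitted from Theorem~\ref{theoremMain}.

\begin{example}
Let $\chi:\Lambda\to\R$ be a nonzero homomorphism. The map
\[
g\mapsto\int_\T\chi(gx-x)\,dx
\]
is a homomorphism from $\IET(\Lambda)$ to $\R$, and it is unbounded on the rotations. Thus the rotations do not form a rigid subset of $\IET(\Lambda)$, although they have no singularity.
\end{example}

\end{document}
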